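\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{parskip}
\usepackage[bookmarks=false]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{assumption}{Assumption}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title[Existence of calibrated LSV models]{Schr\"odinger Bridge Approximations and the Existence of Calibrated Local Stochastic Volatility Models}
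\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a local volatility diffusion and a stochastic volatility factor. The calibration problem asks for a leverage function under which the combined model has the same time marginals as the diffusion. It is a McKean--Vlasov equation with a conditional expectation in the denominator of the diffusion coefficient, and its solvability for the models used in practice is a long-standing question. Under Fisher information bounds on the two marginal flows, we prove that a solution exists on any time interval, from a deterministic spot, for every correlation in $(-1,1)$. The volatility factor need not be bounded, bounded away from zero, or close to a constant. The result covers the Heston model with or without the Feller condition, the SABR and multifactor Bergomi models with arbitrary volatility of volatility, and general uncorrelated volatility processes. Under an additional negative moment bound the solution is strong. The proof approximates the joint law of price and factor by a curve of Schr\"odinger bridges that have exactly the prescribed marginals, and rests on a dissipation inequality for their mutual information.
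\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix $T>0$ and $x_0\in\R$. Let $(\rho_t,\ t\in(0,T])$ be the marginal densities of the logarithm of a forward price in the \textbf{local volatility} model \cite{Dup94}
\begin{align}\label{eq:lv}
 d\overline X_t=-\tfrac12\sigma^2(t,\overline X_t)\,dt+\sigma(t,\overline X_t)\,dW_t,\qquad \overline X_0=x_0 .
\end{align}
Its generator is $\cA_t=\frac12\sigma^2(t,x)(\partial_x^2-\partial_x)$. The curve $(\rho_t)$ carries the same information as the prices of all European options. We write $\rho_t$ for both the density and the measure.

A \textbf{stochastic volatility factor} is a diffusion in $\R^d$,
\begin{align}\label{eq:factor}
 dY_t=\beta(t,Y_t)\,dt+\xi(t,Y_t)\,dB_t,\qquad Y_0\sim\nu_0,
\end{align}
together with a Borel function $f:[0,T]\times\R^d\to\R$. Here $B$ is a Brownian motion in $\R^{d'}$. We write $\cG_t$ for the generator of \eqref{eq:factor}, $\nu_t$ for the law of $Y_t$, and $V_t=f^2(t,Y_t)$ for the variance. The noise driving the price is
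\[
 W=r\cdot B+\sqrt{1-|r|^2}\,B^\perp,\qquad r\in\R^{d'},\quad |r|<1,
\]
where $B^\perp$ is an independent scalar Brownian motion.

A \textbf{local stochastic volatility} (LSV) model combines the two through a \textbf{leverage function} $L$:
\begin{align}\label{eq:lsv}
 dX_t=-\tfrac12(\sigma L)^2(t,X_t)\,V_t\,dt+(\sigma L)(t,X_t)\,f(t,Y_t)\,dW_t,\qquad X_0=x_0 .
\end{align}
The Markov projection \cite{Gyo86,BS13} of \eqref{eq:lsv} is \eqref{eq:lv} when
\begin{align}\label{eq:cal}
 L(t,X_t)^2\;\E[V_t\mid X_t]=1 .
\end{align}
We call the model \textbf{calibrated} if \eqref{eq:cal} holds and $X_t\sim\rho_t$ for every $t\in(0,T]$.

The conditional expectation in \eqref{eq:cal} depends on $L$. Thus \eqref{eq:factor}--\eqref{eq:cal} is a McKean--Vlasov equation, and its diffusion coefficient is not a weakly continuous function of the law. It is solved numerically as a matter of routine \cite{Lip02,GHL12}. Whether a solution exists has been posed repeatedly as an open problem; see \cite[Chapter 11]{GHL14} and \cite{JZ20,LSZ20,BBBS24}. We answer it under the two assumptions below.

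Let $\cT(\R^k)=\R+C_c^\infty(\R^k)$ be the smooth functions that equal a constant outside a compact set. A function of time is \emph{locally bounded} if it is bounded on $[t_0,T]$ for each $t_0>0$. No rate is imposed as $t_0\downarrow0$.

\begin{assumption}[Market]\label{as:market}
The functions $\sigma$ and $\rho$ are positive, and $\sigma,\partial_x\sigma,\rho,\partial_x\rho,\partial_t\rho$ are continuous on $(0,T]\times\R$. Put $\omega=\sigma\rho$.
\begin{itemize}
\item[(A1)] $\rho_t\to\delta_{x_0}$ weakly as $t\downarrow0$, $\int_0^T\!\int\sigma^2d\rho_t\,dt<\infty$, and $\int\varphi\,\partial_t\rho_t\,dx=\int\cA_t\varphi\,d\rho_t$ for all $\varphi\in\cT(\R)$ and $t\in(0,T]$.
\item[(A2)] For some $s>1$, the following function of $t$ is locally bounded:
\[
 \int\Big(\sigma^2+|\log\omega_t|+\Big|\frac{\partial_x\omega_t}{\rho_t}\Big|^2+\Big|\frac{\partial_t\rho_t}{\rho_t}\Big|^{s}\Big)d\rho_t .
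\]
\end{itemize}
\end{assumption}

Let $\Gamma_t=(\xi(t,y)r)\cdot\nabla_y$ be the derivative in the direction in which the factor is correlated with the price.

\begin{assumption}[Factor]\label{as:factor}
The coefficients $\beta,\xi$ are continuous, and $(\nu_t)$ is the marginal flow of a weak solution of \eqref{eq:factor} with $\E\int_0^T(|\beta|+|\xi|^2)(t,Y_t)\,dt<\infty$.
\begin{itemize}
\item[(B1)] For some $\delta>0$, the function $t\mapsto\E[V_t+V_t^{-\delta}]$ is locally bounded.
\item[(B2)] For $t\in(0,T]$ there are $c_t\in\R$ and $\kappa_t\in L^2(\nu_t)$, with $\norm{\kappa_t}_{L^2(\nu_t)}$ locally bounded, such that
\begin{align}\label{eq:ibp}
 \int f\,\Gamma_t\psi\,d\nu_t=-\int(c_t+f\kappa_t)\,\psi\,d\nu_t\qquad\text{for all }\psi\in\cT(\R^d).
\end{align}
\end{itemize}
\end{assumption}

Condition (B2) is a Fisher information bound for $\nu_t$ in a single direction, and it holds trivially when $r=0$. The constant $c_t$ accommodates volatilities that reach zero. The factor need not be elliptic.

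\begin{maintheorem}[Theorem \ref{thm:exist}]\label{main:1}
Under Assumptions \ref{as:market} and \ref{as:factor}, there is a Borel leverage function $L$ for which \eqref{eq:factor}--\eqref{eq:lsv} has a calibrated weak solution on $[0,T]$.
\end{maintheorem}

In applications one computes $L$ once and then simulates \eqref{eq:lsv} as an ordinary SDE. For this to be meaningful, $L$ must determine the process. This is our second result.

\begin{maintheorem}[Theorem \ref{thm:strong}]\label{main:2}
Suppose in addition that \eqref{eq:factor} is pathwise unique, that the paths of $V$ are a.s.\ locally bounded, and that $\E[V_t^{-q}]$ is locally bounded for some $q>1$. Then $L$ can be chosen so that \eqref{eq:factor}--\eqref{eq:lsv} has a pathwise unique strong solution, and this solution is calibrated.
\end{maintheorem}

The hypotheses are verified for the standard models in the Appendix, with the following outcome.

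\begin{cor*}[Propositions \ref{prop:market} and \ref{prop:factors}]
Let $\sigma$ be bounded away from zero, and let $\sigma,\partial_x\sigma,\partial_x^2\sigma$ be bounded and H\"older continuous on $[0,T]\times\R$. A calibrated LSV model exists for
\begin{enumerate}
\item the Heston factor, with arbitrary positive parameters and any $|r|<1$;
\item the SABR, Scott and multifactor Bergomi factors, with arbitrary volatility of volatility and any $|r|<1$;
\item every c\`adl\`ag variance process that satisfies \textup{(B1)} and is independent of $W$.
\end{enumerate}
The solution is strong in case \textup{(1)} under the strict Feller condition, and always in case \textup{(2)}.
\end{cor*}

Two comments on the scope of these results are in order. First, numerical calibration is known to deteriorate when the volatility of volatility is large, which has raised the possibility that no solution exists in that regime \cite{GHL12,GHL14}. For local volatilities as in the Corollary, this possibility does not occur. Second, we do not prove that the leverage function is unique. Main Theorem \ref{main:2} gives uniqueness of the process for the $L$ that we construct. We also do not treat $|r|=1$, rough volatility with $r\neq0$, or factors whose coefficients depend on $X$.

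\subsection{Related Works}

\textbf{The calibration problem.} Abergel and Tachet \cite{AT10} solve the associated forward equation on a bounded domain, for short time and in a perturbative regime. Jourdain and Zhou \cite{JZ20} obtain global existence for a factor with finitely many states, under a restriction on the set of values of $f^2$. Mustapha \cite{Mus24} proves strong well-posedness for a finite-state factor, again with a restriction on these values. Lacker, Shkolnikov and Zhang \cite{LSZ20} construct stationary solutions for time-homogeneous coefficients and independent Brownian motions. Djete \cite{Dje22} obtains existence for a suitably restricted choice of the stochastic volatility parameters. Regularized and time-discretized versions of the equation are studied in \cite{BBBS24,FJWZ25}. Some of these works have features that ours lacks, such as price-dependent jump rates in \cite{JZ20} and uniqueness statements in \cite{LSZ20,Mus24}. We know of no earlier existence theorem for \eqref{eq:factor}--\eqref{eq:cal} with a general local volatility and a Heston, SABR or Bergomi factor.

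\textbf{Origin of the method.} We take our strategy from Mulcahy and Pal \cite{MP26}, who study a different question, the small temperature expansion of entropic Brenier maps. They design approximations that have the prescribed marginals exactly. The Schr\"odinger potentials then cancel from every entropy comparison, and a Markov projection expresses what remains through the Fisher information of a known marginal flow \cite[Sections 2--4]{MP26}. They use this to approximate a Schr\"odinger bridge by a diffusion. We use it in the opposite direction, to construct a diffusion from Schr\"odinger bridges.

Several other ingredients have precedents. Matching moments within an exponential family is the projection filter of \cite{BHL99} and the entropy closure of \cite{Lev96}. Regularizing in the entropy variable is standard for cross-diffusion systems \cite{Jun15}. Tilting a conditional law by the variance is the transformation used in \cite{LSZ20} for the stationary problem. A McKean--Vlasov diffusion that preserves two marginals and dissipates entropy, with the conditional expectations in the drift, appears in \cite{CLP23}. Section \ref{sec:strong} combines the local time argument of Le Gall \cite{LeG83} with maximal functions, in the spirit of \cite{CJ18}.

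\subsection{AI Disclosure}
This paper was produced by an AI system and has not been refereed. The account of earlier work on the calibration problem is given from memory and may omit recent preprints.

\section{An outline of the ideas behind the proofs}\label{sec:outline}

\textbf{Idea 1: Only the coupling is unknown.} In a calibrated model, $X_t\sim\rho_t$ and $Y_t\sim\nu_t$. We therefore look for a curve of couplings $p_t=h_t\,\rho_t\otimes\nu_t$ that solves the forward equation. Weak compactness of such curves is immediate. The difficulty is that $m_t(x)=\E[V_t\mid X_t=x]$ enters nonlinearly, so it must converge strongly. This calls for a bound on an $x$-derivative of the conditional law of the factor.

\textbf{Idea 2: Keep both marginals exact.} If one mollifies $m_t$, the marginal of $X_t$ is no longer known. Following \cite{MP26}, we never leave the set of exact couplings. We impose the forward equation only for finitely many test functions $e_1,\dots,e_n$, and take $p_t$ to be a static Schr\"odinger bridge from $\rho_t$ to $\nu_t$:
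\[
 \log h_t(x,y)=\sum_{j\le n}\theta_j(t)e_j(x,y)+\varphi_t(x)+\psi_t(y).
\]
By the Markov projection identity, the forward equation holds automatically for functions of $x$ alone and of $y$ alone. In particular it holds for the potentials $\varphi_t$ and $\psi_t$. Hence $\log h_t$ is an admissible test function, and the mutual information of the approximation obeys the same balance law as that of a true solution.

\textbf{Idea 3: Tilt by the variance.} Let $g=Vh/m$ be the density of the conditional law of the factor after tilting by $V$. The motion of $X$ contributes
\[
 -\frac12\iint\sigma^2\,\frac{|\partial_xg|^2}{g}\,d\nu_t\,d\rho_t+\int\cA_t\log m\,d\rho_t
\]
to the time derivative of the mutual information. The second term contains two derivatives of the unknown $m$. Because the marginal is exactly $\rho_t$, it equals $\int\log m\;\partial_t\rho_t\,dx$, which contains none and is bounded by Jensen's inequality. No smallness is needed. The terms due to correlation are absorbed because $|r|<1$.

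\textbf{Idea 4: The dissipation forgets the initial time.} The bounds in our assumptions blow up as $t\downarrow0$. However, the dissipation dominates the square of the mutual information. The resulting Riccati inequality gives estimates at positive times that do not depend on the behavior near $t=0$.

\section{Preliminaries}\label{sec:prelim}

Assumptions \ref{as:market} and \ref{as:factor} are in force from here to the Appendix. When $t\in(0,T]$ is fixed we often omit it, and we regard $f$ and $V=f^2$ as functions of $y$.

\subsection{Couplings and the Markov Projection}

Let $\Pi_t$ be the weakly compact set of couplings of $\rho_t$ and $\nu_t$. For $p\in\Pi_t$ put $m_p(x)=\E_p[V\mid X=x]$. By Jensen's inequality,
\begin{align}\label{eq:jensen}
 \int(m_p+m_p^{-\delta})\,d\rho_t\le\E[V_t+V_t^{-\delta}] .
\end{align}
In particular $0<m_p<\infty$ a.e. The generator of \eqref{eq:factor}--\eqref{eq:lsv} with $L=m_p^{-1/2}$ is
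\begin{align}\label{eq:gen}
 \cL^p_t=\frac{V}{m_p}\,\cA_t+\frac{\sigma f}{\sqrt{m_p}}\,\Gamma_t\partial_x+\cG_t .
\end{align}
Since $\E_p[V/m_p\mid X]=1$, we have the \textbf{Markov projection identity}
\begin{align}\label{eq:proj}
 \int\cL^p_t\big(\varphi(x)+\psi(y)\big)\,dp=\int\cA_t\varphi\,d\rho_t+\int\cG_t\psi\,d\nu_t,\qquad\varphi\in\cT(\R),\ \psi\in\cT(\R^d).
\end{align}
Moreover, for $e\in C_c^\infty(\R^{1+d})$ and $t_0>0$ there is a constant $C$ such that, for all $t\in[t_0,T]$ and $p\in\Pi_t$,
\begin{align}\label{eq:genbound}
 |\cL^p_te|\le C\,(1+V/m_p),\qquad \int|\cL^p_te|\,dp\le 2C .
\end{align}

\begin{definition}
A coupling $p=h\,\rho_t\otimes\nu_t$ is \textbf{regular} if $\log h=e(x,y)+\varphi(x)+\psi(y)$ with $e\in C_c^\infty(\R^{1+d})$, $\varphi\in\cT(\R)$ and $\psi\in\cT(\R^d)$, and if
\begin{align}\label{eq:schr}
 \int h(x,\cdot)\,d\nu_t=1\ \text{ for every }x,\qquad \int h(\cdot,y)\,d\rho_t=1\ \text{ for every }y .
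\end{align}
\end{definition}

For regular $p$ we use the version $m=m_p=\int Vh\,d\nu_t$, for which $\log m\in\cT(\R)$. Define
\begin{align}\label{eq:tilt}
 g=\frac{Vh}{m},\qquad A=\partial_x\log h-(\log m)',\qquad i(x)=\int gA^2\,d\nu_t .
\end{align}
Then $\int g\,d\nu_t=1$ and $\partial_xg=gA$. Differentiating $\int g\,d\nu_t=1$ twice and $\int h\,d\nu_t=1$ once gives
\begin{align}\label{eq:means}
 \int gA\,d\nu_t=0,\qquad \int g\,\partial_xA\,d\nu_t=-i,\qquad \int hA\,d\nu_t=-(\log m)' .
\end{align}
By Cauchy--Schwarz, $\int|\partial_xg|\,d\nu_t\le\sqrt i$. The \textbf{mutual information} and the \textbf{dissipation} of $p$ are
\[
 H_t(p)=\int\log h\,dp\ \ge0,\qquad I_t(p)=\int\sigma^2\,i\,d\rho_t=\int\frac{\sigma^2V}{m}A^2\,dp .
\]
The next lemma shows that a bound on the dissipation suffices for passing to limits.

\begin{lemma}\label{lem:stab}
Fix $t\in(0,T]$ and let $p_n\to p$ weakly in $\Pi_t$. Write $m_n=m_{p_n}$.
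\begin{enumerate}
\item If the $p_n$ are regular and $\sup_nI_t(p_n)<\infty$, then $m_n\to m_p$ in $L^1(\rho_t)$.
\item If $m_n\to m_p$ in $L^1(\rho_t)$, then $\int\cL^{p_n}_te\,dp_n\to\int\cL^p_te\,dp$ for every $e\in C_c^\infty(\R^{1+d})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\eta>0$ set
\[
 \ell_{n,\eta}=\int\frac{g_n}{\max(V,\eta)}\,d\nu=\frac{1-u_{n,\eta}}{m_n},\qquad\text{where } u_{n,\eta}=\int(1-V/\eta)_+\,h_n\,d\nu .
\]
We have $0\le\ell_{n,\eta}\le1/\eta$ and $|\ell_{n,\eta}'|\le\sqrt{i_n}/\eta$. Since $\sigma^2\rho$ is bounded below on compact sets, $(\ell_{n,\eta})_n$ is bounded in $H^1_{\mathrm{loc}}(\R)\cap L^\infty(\R)$. It is therefore relatively compact in $L^1(\rho)$. Next,
\[
 0\le\frac1{1+m_n}-\frac{\ell_{n,\eta}}{1+\ell_{n,\eta}}\le u_{n,\eta},\qquad \int u_{n,\eta}\,d\rho\le\nu(V<\eta),
\]
and $\nu(V<\eta)\to0$ as $\eta\downarrow0$. Hence the sequence $1/(1+m_n)$ is totally bounded in $L^1(\rho)$, and every subsequence of $(m_n)$ has a further subsequence that converges a.e.\ in $[0,\infty]$.

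The $m_n$ are conditional expectations of random variables with a common integrable law, so they are uniformly integrable. The convergence thus holds in $L^1(\rho)$. To identify the limit, let $\chi\in C_b(\R)$ and approximate $V$ in $L^1(\nu)$ by bounded continuous functions. This gives $\int\chi m_n\,d\rho=\int\chi V\,dp_n\to\int\chi V\,dp=\int\chi m_p\,d\rho$.

(2) The functions $f$ and $m_p$ are limits of continuous functions in $\nu$-probability and $\rho$-probability. These approximations are uniform over $\Pi_t$, because the marginals are fixed. Hence the law of $(x,y,f(y),m_n(x))$ under $p_n$ converges weakly to the law of $(x,y,f(y),m_p(x))$ under $p$. Since $m_p>0$ a.e., the law of $\cL_t^{p_n}e$ under $p_n$ converges to that of $\cL^p_te$ under $p$.

By \eqref{eq:genbound}, it remains to show that $V/m_n$ is uniformly integrable under $p_n$. For $R,\eta>0$, splitting according to whether $m_n\le\eta$ gives
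\[
 \int_{\{V/m_n>R\}}\frac{V}{m_n}\,dp_n\le\rho(m_n\le\eta)+\frac1\eta\int_{\{V>R\eta\}}V\,d\nu .
\]
The first term is at most $C\eta^\delta$ by \eqref{eq:jensen}. Let $R\to\infty$ and then $\eta\downarrow0$.
\end{proof}

\subsection{Schr\"odinger Bridges with Moving Marginals}

\begin{fact}[Schr\"odinger system, see \cite{CL20}]\label{fact:schr}
Let $\rho,\nu$ be probability measures and let $e(x,y)$ be bounded and measurable. There are $\varphi\in L^\infty(\rho)$ and $\psi\in L^\infty(\nu)$ such that $\exp(e+\varphi+\psi)\,\rho\otimes\nu$ is a coupling of $\rho$ and $\nu$. They are unique up to $(\varphi,\psi)\mapsto(\varphi+a,\psi-a)$ with $a\in\R$.
\end{fact}

Fix $\be=(e_1,\dots,e_n)$ with $e_j\in C_c^\infty(\R^{1+d})$. For $t\in(0,T]$ and $\theta\in\R^n$, apply Fact \ref{fact:schr} to $\rho_t$, $\nu_t$ and $\theta\cdot\be$, with the normalization $\int\exp(\psi)\,d\nu_t=1$. Define the potentials at every point by
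\begin{align}\label{eq:pot}
 \varphi_{t,\theta}(x)=-\log\int\exp(\theta\cdot\be+\psi_{t,\theta})\,d\nu_t,\qquad
 \psi_{t,\theta}(y)=-\log\int\exp(\theta\cdot\be+\varphi_{t,\theta})\,d\rho_t .
\end{align}
Set $h_{t,\theta}=\exp(\theta\cdot\be+\varphi_{t,\theta}+\psi_{t,\theta})$ and $p_{t,\theta}=h_{t,\theta}\,\rho_t\otimes\nu_t$.

By \eqref{eq:pot}, $|\varphi_{t,\theta}|\le\norm{\theta\cdot\be}_\infty$ and $|\psi_{t,\theta}|\le2\norm{\theta\cdot\be}_\infty$. Each potential is smooth and equals a constant outside a compact set that depends only on $\be$. Its derivatives of any given order are bounded, uniformly in $t$ and locally uniformly in $\theta$. In particular $p_{t,\theta}$ is regular. The Arzel\`a--Ascoli theorem, the weak continuity of $(\rho_t)$ and $(\nu_t)$, and the uniqueness in Fact \ref{fact:schr} show that the potentials depend continuously on $(t,\theta)$ in the $C^2_b$ norm.

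\begin{lemma}\label{lem:envelope}
The function $S(t,\theta)=\int\theta\cdot\be\,dp_{t,\theta}-H_t(p_{t,\theta})$ is $C^1$ on $(0,T]\times\R^n$ and convex in $\theta$. With $p=p_{t,\theta}$,
\begin{align}\label{eq:envelope}
 \nabla_\theta S=\int\be\,dp,\qquad \partial_tS=-\int\cL^{p}_t(\varphi_{t,\theta}+\psi_{t,\theta})\,dp .
\end{align}
\end{lemma}

\begin{proof}
For $\varphi\in\cT(\R)$ and $\psi\in\cT(\R^d)$ let $h=\exp(\theta\cdot\be+\varphi+\psi)$ and
\[
 \Phi(t,\theta;\varphi,\psi)=\iint h\,d\rho_t\,d\nu_t-1-\int\varphi\,d\rho_t-\int\psi\,d\nu_t .
\]
This is jointly convex in $(\theta,\varphi,\psi)$. Its first variation in $(\varphi,\psi)$ vanishes at the potentials \eqref{eq:pot}, where its value is $S(t,\theta)$. Thus $S=\min_{\varphi,\psi}\Phi$, and $S$ is convex in $\theta$.

For fixed $(\varphi,\psi)$ we have $\nabla_\theta\Phi=\iint\be\,h\,d\rho_t\,d\nu_t$ and
\[
 \partial_t\Phi=\iint(\cA_t+\cG_t)h\,d\rho_t\,d\nu_t-\int\cA_t\varphi\,d\rho_t-\int\cG_t\psi\,d\nu_t .
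\]
Indeed, the forward equations for $\rho_t$ and $\nu_t$ give the one for $\rho_t\otimes\nu_t$ on products of test functions. It extends to $C_c^\infty(\R^{1+d})$ by density, and $h-\exp(\varphi)\exp(\psi)\in C_c^\infty(\R^{1+d})$.

An increment $S(t',\theta')-S(t,\theta)$ lies between the two increments of $\Phi$ obtained by freezing the potentials at $(t,\theta)$ and at $(t',\theta')$. The potentials are continuous in $C_b^2$, so $S$ is $C^1$ and its derivatives are those of $\Phi$ at the minimizer. There, \eqref{eq:schr} gives $\int\cA_th\,d\nu_t=0$ and $\int\cG_th\,d\rho_t=0$. Now apply \eqref{eq:proj}.
\end{proof}

\subsection{The Superposition Principle}

\begin{fact}[Theorem 2.5 in \cite{Tre16}, with Theorem II.7.1$'$ in \cite{IW89}]\label{fact:super}
Let $b$ and $\Sigma$ be Borel coefficients on $[0,T]\times\R^k$, and let $\cL_t=b\cdot\nabla+\frac12\mathrm{Tr}(\Sigma\Sigma^\top\nabla^2)$. Let $(p_t,\ t\in[0,T])$ be a weakly continuous curve of probability measures with $\int_0^T\!\int(|b|+|\Sigma|^2)\,dp_t\,dt<\infty$. If $\partial_tp_t=\cL_t^*p_t$ in distributions on $(0,T)\times\R^k$, then the SDE with coefficients $(b,\Sigma)$ has a weak solution whose law at time $t$ is $p_t$ for every $t\in[0,T]$.
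\end{fact}

\section{Existence of the Calibrated Model}\label{sec:exist}

This section proves Main Theorem \ref{main:1}, which we now state in full.

\begin{theorem}\label{thm:exist}
Under Assumptions \ref{as:market} and \ref{as:factor}, there are a Borel function $L:(0,T]\times\R\to[0,\infty)$ and a weak solution of \eqref{eq:factor}--\eqref{eq:lsv} on $[0,T]$ such that, for every $t\in(0,T]$,
\[
 X_t\sim\rho_t,\qquad Y_t\sim\nu_t,\qquad L(t,X_t)^2\;\E[V_t\mid X_t]=1\quad\text{a.s.}
\]
\end{theorem}

Choose a sequence $(e_j)\subset C_c^\infty(\R^{1+d})$ such that every function in $C_c^\infty(\R^{1+d})$ is a $C^2$ limit of terms of the sequence supported in a common compact set. The theorem is a consequence of the following approximation result.

\begin{proposition}\label{prop:approx}
There are weakly continuous curves of regular couplings $p^n_t\in\Pi_t$, defined for $t\in[T/(n+1),T]$, such that for every $t_0\in(0,T)$ and every $j$,
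\begin{gather}
 \lim_{n\to\infty}\ \sup_{t\in[t_0,T]}\Big|\int e_j\,dp^n_t-\int e_j\,dp^n_{t_0}-\int_{t_0}^t\!\int\cL^{p^n_\tau}_\tau e_j\,dp^n_\tau\,d\tau\Big|=0,\label{eq:consistent}\\
 \limsup_{n\to\infty}\int_{t_0}^TI_t(p^n_t)\,dt<\infty .\label{eq:dissip}
\end{gather}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
\textbf{Step 1: Extract a limit curve.} By \eqref{eq:genbound} and \eqref{eq:consistent}, the functions $t\mapsto\int e_j\,dp^n_t$ are within $o(1)$ of an equi-Lipschitz family on $[t_0,T]$. Along a diagonal subsequence they converge locally uniformly on $(0,T]$ for every $j$. Each $\Pi_t$ is compact and the $e_j$ separate measures. Hence $p^n_t\to p_t\in\Pi_t$ weakly for every $t\in(0,T]$, and $t\mapsto p_t$ is weakly continuous. Since $\rho_t\to\delta_{x_0}$ and $\nu_t\to\nu_0$, the curve extends continuously to $t=0$ with $p_0=\delta_{x_0}\otimes\nu_0$.

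Let $m_t=m_{p_t}$ and $m^n_t=m_{p^n_t}$. Lebesgue differentiation in $x$ provides a version of $m_t(x)$ that is jointly Borel and valid for every $t$. Set $L=m^{-1/2}$ where $0<m<\infty$, and $L=1$ elsewhere.

\textbf{Step 2: The conditional variances converge strongly.} Let $\Delta_n(t)=\norm{m^n_t-m_t}_{L^1(\rho_t)}$. This is at most $2\E V_t$, which is bounded on $[t_0,T]$. By Lemma \ref{lem:stab}(1), for every $t$ and every $R>0$,
\[
 \Delta_n(t)\,\one\{I_t(p^n_t)\le R\}\to0 .
\]
By \eqref{eq:dissip}, the set of $t\in[t_0,T]$ with $I_t(p_t^n)>R$ has measure at most $C/R$ for large $n$. Dominated convergence gives $\limsup_n\int_{t_0}^T\Delta_n\,dt\le C'/R$, and $R$ is arbitrary. After passing to a further subsequence, $\Delta_n(t)\to0$ for a.e.\ $t\in(0,T]$.

\textbf{Step 3: Pass to the SDE.} Lemma \ref{lem:stab}(2) and \eqref{eq:genbound} allow us to take the limit in \eqref{eq:consistent}:
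\[
 \int e\,dp_t-\int e\,dp_{t_0}=\int_{t_0}^t\!\int\cL^{p_\tau}_\tau e\,dp_\tau\,d\tau,\qquad0<t_0\le t\le T .
\]
This holds for $e=e_j$, and hence for all $e\in C_c^\infty(\R^{1+d})$ by the choice of $(e_j)$. It is the forward equation of \eqref{eq:factor}--\eqref{eq:lsv} with the function $L$ of Step 1. The coefficients of $Y$ are integrable by Assumption \ref{as:factor}. Those of $X$ are integrable because
\[
 \int_0^T\!\!\int\sigma^2L^2V\,dp_t\,dt=\int_0^T\!\!\int\sigma^2\,d\rho_t\,dt<\infty .
\]
Fact \ref{fact:super} yields a weak solution with $(X_t,Y_t)\sim p_t$ for all $t$. Its marginals are $\rho_t$ and $\nu_t$, and $\E[V_t\mid X_t]=m_t(X_t)=L(t,X_t)^{-2}$ a.s.
\end{proof}

\subsection{Proof of Proposition \ref{prop:approx}}

The proof uses Theorem \ref{thm:info}, which is established in Section \ref{sec:info}. With $\gamma=(1-|r|)/4$, it provides a locally bounded function $K_t$ such that every regular $p=h\,\rho_t\otimes\nu_t$ satisfies
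\begin{align}\label{eq:info}
 \int\cL^p_t\log h\,dp\le-\gamma I_t(p)+K_t,\qquad H_t(p)\le\sqrt{I_t(p)}+K_t .
\end{align}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Fix $n$. Put $\eps=1/n$, $t_n=T/(n+1)$ and $\be=(e_1,\dots,e_n)$.

\textbf{Step 1: An ODE for the moments.} With $S$ as in Lemma \ref{lem:envelope}, define for $z\in\R^n$
\[
 \cE(t,z)=\max_{\theta\in\R^n}\Big\{\theta\cdot z-S(t,\theta)-\frac\eps2|\theta|^2\Big\}.
\]
The objective is strongly concave and $\nabla_\theta S$ is bounded. The maximizer $\theta(t,z)$ is therefore unique and locally bounded, and hence continuous. As in Lemma \ref{lem:envelope}, it follows that $\cE$ is $C^1$, with $\nabla_z\cE=\theta$ and $\partial_t\cE=-\partial_tS(t,\theta)$ at $\theta=\theta(t,z)$. By \eqref{eq:envelope},
\begin{align}\label{eq:legendre}
 z=\int\be\,dp_{t,\theta}+\eps\theta,\qquad\cE(t,z)=H_t(p_{t,\theta})+\frac\eps2|\theta|^2 .
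\end{align}
Consider the initial value problem
\begin{align}\label{eq:ode}
 \dot z_t=\int\cL_t^{p_{t,\theta_t}}\be\;dp_{t,\theta_t}-\eps^2|\theta_t|^2\theta_t,\qquad\theta_t=\theta(t,z_t),\qquad z_{t_n}=\iint\be\,d\rho_{t_n}d\nu_{t_n} .
\end{align}
The right-hand side is Borel in $t$. It is continuous in $z$ by dominated convergence, and bounded on bounded subsets of $[t_n,T]\times\R^n$ by \eqref{eq:genbound}. Carath\'eodory's theorem gives an absolutely continuous solution, which can be continued as long as it stays bounded. Set $p^n_t=p_{t,\theta_t}$, $h_t=h_{t,\theta_t}$ and $E_t=\cE(t,z_t)\ge0$.

\textbf{Step 2: The entropy balance.} By the chain rule, \eqref{eq:envelope} and \eqref{eq:ode}, for a.e.\ $t$,
\begin{align*}
 \dot E_t=\theta_t\cdot\dot z_t-\partial_tS(t,\theta_t)
 &=\int\cL_t^{p^n_t}\big(\theta_t\cdot\be+\varphi_{t,\theta_t}+\psi_{t,\theta_t}\big)\,dp^n_t-\eps^2|\theta_t|^4\\
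 &=\int\cL_t^{p^n_t}\log h_t\,dp^n_t-\eps^2|\theta_t|^4 .
\end{align*}
The first inequality in \eqref{eq:info} now gives
\begin{align}\label{eq:balance}
 \dot E_t\le-\gamma I_t(p^n_t)-\eps^2|\theta_t|^4+K_t .
\end{align}
Thus $E_t$ is bounded on the interval of existence. By \eqref{eq:legendre}, so are $\theta_t$ and $z_t$. The solution therefore exists on all of $[t_n,T]$.

\textbf{Step 3: Bounds independent of $n$.} Fix $t_0\in(0,T)$ and let $n$ be so large that $t_n\le t_0/2$. Below, $C$ depends on $t_0$ but not on $n$. By \eqref{eq:legendre} and the second inequality in \eqref{eq:info},
\[
 E_t^2\le3\big(I_t(p_t^n)+K_t^2+\eps^2|\theta_t|^4\big).
\]
Since $\gamma\le1$, inequality \eqref{eq:balance} yields $\dot E_t\le-\frac\gamma3E_t^2+C$ on $[t_0/2,T]$. The function
\[
 t\mapsto\frac{3}{\gamma(t-t_0/2)}+\sqrt{3C/\gamma}
\]
is a supersolution of the corresponding equation and blows up at $t_0/2$, so it dominates $E_t$. Hence $E_t\le C$ on $[t_0,T]$, with a new constant. Integrating \eqref{eq:balance} over $[t_0,T]$ proves \eqref{eq:dissip}.

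Finally, $\eps|\theta_t|^2\le2E_t$ shows that $\eps|\theta_t|$ and $\eps^2|\theta_t|^3$ are both $O(\sqrt\eps)$, uniformly on $[t_0,T]$. For $n\ge j$, integrate the $j$th component of \eqref{eq:ode} and use the first identity in \eqref{eq:legendre}. This proves \eqref{eq:consistent}.
\end{proof}

\section{Mutual Information Bound}\label{sec:info}

We now prove the two inequalities used above. They concern a single coupling at a single time.

\begin{theorem}\label{thm:info}
Let $\gamma=(1-|r|)/4$. Under Assumptions \ref{as:market} and \ref{as:factor}, there is a locally bounded function $K_t$ such that, for all $t\in(0,T]$ and all regular $p=h\,\rho_t\otimes\nu_t$,
\begin{align}
 \int\cL^p_t\log h\,dp&\le-\gamma I_t(p)+K_t,\label{eq:info1}\\
 H_t(p)&\le\sqrt{I_t(p)}+K_t .\label{eq:info2}
\end{align}
\end{theorem}

\begin{proof}
We omit $t$ and use the notation \eqref{eq:tilt}. Put $I=I_t(p)$, $L=m^{-1/2}\in\cT(\R)$, and
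\[
 J=\int|\xi^\top\nabla_y\log h|^2\,dp,\qquad F=\norm{\omega'/\rho}_{L^2(\rho)},\qquad k=\norm{\kappa}_{L^2(\nu)} .
\]
Both $F$ and $k$ are locally bounded in $t$. We have $\omega\in W^{1,1}(\R)$, because $\int\omega\,dx=\int\sigma\,d\rho<\infty$ and $\norm{\omega'}_{L^1}\le F$. The function $A$ is bounded and vanishes for large $|x|$, while $\nabla_y\log h$ is bounded and vanishes for large $|y|$. All the integrals below are therefore finite. Steps 1 to 3 treat the three terms of \eqref{eq:gen}.

\textbf{Step 1: The price term.} Since $\partial_x\log h=A+(\log m)'$,
\[
 \cA\log h=\tfrac12\sigma^2(\partial_xA-A)+\cA\log m .
\]
Integrate against $(V/m)\,p=g\,\rho\otimes\nu$. By \eqref{eq:means} and (A1),
\[
 \int\frac Vm\,\cA\log h\,dp=-\frac12I+\int\cA\log m\,d\rho=-\frac12I+\int\log m\;\partial_t\rho\,dx .
\]
Let $s'$ be the exponent conjugate to $s$. We have $|\log m|^{s'}\le C(m+m^{-\delta})$, with $C$ depending only on $s$ and $\delta$. By H\"older's inequality, \eqref{eq:jensen}, (A2) and (B1), there is a locally bounded $R_t$, independent of $p$, such that
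\begin{align}\label{eq:xterm}
 \int\frac Vm\,\cA\log h\,dp\le-\frac12I+R_t .
\end{align}

\textbf{Step 2: The factor term.} We have $h\,\cG\log h=\cG h-\frac12h|\xi^\top\nabla_y\log h|^2$. By \eqref{eq:schr}, $\int\cG h\,d\rho=0$ for every $y$. Therefore
\begin{align}\label{eq:yterm}
 \int\cG\log h\,dp=-\frac12J .
\end{align}

\textbf{Step 3: The correlation term.} Since $m$ does not depend on $y$, we have $\Gamma\partial_x\log h=\Gamma A$. The term to be estimated is thus
\[
 M=\int\sigma Lf\,\Gamma A\,dp=\int\omega L\Big(\int fh\,\Gamma A\,d\nu\Big)dx .
\]
Put $U=\Gamma\log h+\kappa$, so that $\norm{U}_{L^2(p)}\le|r|\sqrt J+k$. For each $x$, both $h(x,\cdot)$ and $(hA)(x,\cdot)$ belong to $\cT(\R^d)$. Write $h\,\Gamma A=\Gamma(hA)-hA\,\Gamma\log h$, apply \eqref{eq:ibp} to $hA$, and use the last identity in \eqref{eq:means}:
\[
 \int fh\,\Gamma A\,d\nu=-\int fAU\,h\,d\nu-c\int hA\,d\nu=-\int fAU\,h\,d\nu+c\,(\log m)' .
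\]
Now $L(\log m)'=-2L'$, and $\int\omega L'\,dx=-\int\omega'L\,dx$ because $\omega L\in W^{1,1}(\R)$. Hence
\begin{align}\label{eq:mixed}
 M=-\int\sigma LfA\;U\,dp+2c\int\omega'L\,dx .
\end{align}
The first term is at most $\sqrt I\,\norm{U}_{L^2(p)}$.

For the second term, apply \eqref{eq:ibp} to $h(x,\cdot)$. This gives $c=-\int fU\,h\,d\nu$ for every $x$. Since $\int f^2h\,d\nu=L^{-2}$, Cauchy--Schwarz yields
\[
 |c|\,L(x)\le\Big(\int U^2h\,d\nu\Big)^{1/2}.
\]
So the second term in \eqref{eq:mixed} is at most $2F\norm{U}_{L^2(p)}$. We conclude that
\begin{align}\label{eq:mterm}
 M\le(\sqrt I+2F)(|r|\sqrt J+k).
\end{align}

\textbf{Step 4: Proof of \eqref{eq:info1}.} Add \eqref{eq:xterm}, \eqref{eq:yterm} and \eqref{eq:mterm}, and use $\sqrt{IJ}\le(I+J)/2$ followed by Young's inequality:
\begin{align*}
 \int\cL^p\log h\,dp&\le-2\gamma(I+J)+k\sqrt I+2F\sqrt J+2Fk+R_t\\
 &\le-\gamma(I+J)+\frac{k^2+4F^2}{4\gamma}+2Fk+R_t .
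\end{align*}

\textbf{Step 5: Proof of \eqref{eq:info2}.} For each $y$, the function $g(\cdot,y)\,\omega$ lies in $W^{1,1}(\R)$. Hence
\[
 \sup_x\,g(x,y)\,\omega(x)\le G(y):=\int\big(|\partial_xg|\,\omega+g\,|\omega'|\big)\,dx .
\]
Using $\int|\partial_xg|\,d\nu\le\sqrt i$ and $\int g\,d\nu=1$, we get $\int G\,d\nu\le\int\sigma\sqrt i\,d\rho+\norm{\omega'}_{L^1}\le\sqrt I+F$. Since $V>0$ $\nu$-a.e., we may write
\[
 \log h=\log(g\omega)-\log\omega+\log m-\log V\qquad p\text{-a.e.}
\]
Integrate against $p$, and apply Jensen's inequality to $\log G$ and to $\log m$:
\[
 H_t(p)\le\log(\sqrt I+F)-\int\log\omega\,d\rho+\log\E V_t-\E\log V_t .
\]
The first term is at most $\sqrt I+F$. The others are locally bounded by (A2) and (B1).
\end{proof}

\section{Strong Solutions}\label{sec:strong}

With a negative moment of the variance, the dissipation also controls the derivative of the leverage function. This gives Main Theorem \ref{main:2}.

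\begin{theorem}\label{thm:strong}
In addition to Assumptions \ref{as:market} and \ref{as:factor}, suppose that \eqref{eq:factor} is pathwise unique, that the paths of $V$ are a.s.\ locally bounded, and that $\E[V_t^{-q}]$ is locally bounded for some $q>1$. Put $u=2q/(q+1)\in(1,2)$. Then the function $L$ constructed in Theorem \ref{thm:exist} satisfies
\begin{align}\label{eq:sobolev}
 \int_{t_0}^T\norm{L(t,\cdot)}^2_{W^{1,u}(-R,R)}\,dt<\infty\qquad\text{for all }t_0\in(0,T),\ R>0 .
\end{align}
For a Borel version of $L$ that is continuous in $x$ for a.e.\ $t$, the system \eqref{eq:factor}--\eqref{eq:lsv} has a pathwise unique strong solution. This solution is calibrated.
\end{theorem}

\begin{proof}
\textbf{Step 1: Regularity of $L$.} Let $p\in\Pi_t$ be regular, and put $L_p=m_p^{-1/2}$ and $w=\E_p[1/V\mid X]$. By Jensen's inequality, $L_p^2\le w$ and $\int w^q\,d\rho_t\le\E V_t^{-q}$. By \eqref{eq:means} and Cauchy--Schwarz,
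\[
 |L_p'|=\frac{L_p}2\Big|\int hA\,d\nu_t\Big|\le\frac{L_p}{2}\,\sqrt i\,\Big(\int\frac{m_p}V\,h\,d\nu_t\Big)^{1/2}=\frac12\sqrt{i\,w}.
\]
On $[t_0,T]\times[-R,R]$, both $\sigma$ and $\rho$ are bounded above and away from zero. Since $\frac1u=\frac12+\frac1{2q}$, H\"older's inequality gives
\[
 \norm{L_p}^2_{W^{1,u}(-R,R)}\le C\,(1+I_t(p)),\qquad t\in[t_0,T].
\]
Let $D(t)=\liminf_nI_t(p^n_t)$, along the subsequence from the proof of Theorem \ref{thm:exist}. By Fatou's lemma and \eqref{eq:dissip}, $D$ is integrable on $[t_0,T]$. When $D(t)<\infty$, choose a subsequence that attains the lower limit. By Lemma \ref{lem:stab}(1), we may assume that $L_{p_t^n}\to L(t,\cdot)$ a.e.\ along it. Weak compactness in $W^{1,u}$ then gives $\norm{L(t,\cdot)}^2_{W^{1,u}(-R,R)}\le C(1+D(t))$, which proves \eqref{eq:sobolev}.

For these $t$, replace $L(t,x)$ by the limit of its local averages in $x$. This is a Borel version that is continuous in $x$. Because $X_t$ has a density, the process from Theorem \ref{thm:exist} remains a calibrated solution.

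\textbf{Step 2: Comparison with a calibrated solution.} Let $(X,Y)$ and $(X',Y')$ solve \eqref{eq:factor}--\eqref{eq:lsv} on one filtered space, with the same Brownian motions and initial values. Suppose that $X_t\sim\rho_t$ for all $t$. We claim that the two solutions coincide.

We have $Y=Y'$ by hypothesis. Put $a_t(x)=\exp(x)\,\sigma(t,x)L(t,x)$. Then $Z=\exp(X)-\exp(X')$ is a continuous local martingale with $Z_0=0$ and
\[
 d\langle Z\rangle_t=|a_t(X_t)-a_t(X'_t)|^2\,V_t\,dt .
\]
Fix $t_0$ and $R$. Let $N_t=\norm{a_t'}_{L^u(-R,R)}$, which is square integrable on $[t_0,T]$ by \eqref{eq:sobolev}. Let $M_t$ be the uncentered Hardy--Littlewood maximal function of $|a_t'|\one_{[-R,R]}$. For a.e.\ $t$ and all $x,x'\in[-R,R]$, the difference $|a_t(x)-a_t(x')|$ is bounded both by $CN_t$ and by $|x-x'|M_t(x)$. Hence
\[
 |a_t(x)-a_t(x')|^2\le C\,N_t\,M_t(x)\,|\exp(x)-\exp(x')| .
\]
Only the point $x$ appears in the maximal function, so we need no information on the law of $X'$. Since $\rho_t$ is bounded on $[-R,R]$ uniformly in $t\in[t_0,T]$, and $u>1$, the maximal inequality gives
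\[
 \E\int_{t_0}^TN_t\,M_t(X_t)\,\one\{|X_t|\le R\}\,dt\le C\int_{t_0}^TN_t^2\,dt<\infty .
\]
The paths of $X$, $X'$ and $V$ are a.s.\ bounded on $[t_0,T]$, and $R$ is arbitrary. Let $\Lambda^z_t$ be the jointly continuous local time of $Z$. By the occupation times formula,
\[
 \int_\R\frac{\Lambda^z_T-\Lambda^z_{t_0}}{|z|}\,dz=\int_{t_0}^T\frac{\one\{Z_t\ne0\}}{|Z_t|}\,d\langle Z\rangle_t<\infty\qquad\text{a.s.}
\]
This forces $\Lambda^0_T=\Lambda^0_{t_0}$, and letting $t_0\downarrow0$ gives $\Lambda_T^0=0$. By Tanaka's formula, $|Z|$ is a nonnegative local martingale started at zero. It vanishes identically, which proves the claim.

\textbf{Step 3: Conclusion.} The construction of Yamada and Watanabe \cite[Section 5.3.D]{KS91} places any two weak solutions on one space, with the same $(Y_0,B,B^\perp)$ and conditionally independent given these. Apply it to the calibrated solution and an arbitrary weak solution. By Step 2 they coincide, so every weak solution has the law of the calibrated one. Step 2 therefore applies to every pair of solutions, which is pathwise uniqueness. Strong existence follows from \cite[Corollary 5.3.23]{KS91}.
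\end{proof}

\section{Appendix}\label{sec:appendix}

We verify the assumptions for the models named in the Introduction.

\subsection{Local Volatility Surfaces}

\begin{proposition}\label{prop:market}
Let $\sigma$ be bounded away from zero, and let $\sigma,\partial_x\sigma,\partial_x^2\sigma$ be bounded and H\"older continuous on $[0,T]\times\R$. Then the marginals of \eqref{eq:lv} satisfy Assumption \ref{as:market}.
\end{proposition}

\begin{proof}
The density $\rho$ is the fundamental solution of $\partial_t\rho=\frac12(\partial_x^2+\partial_x)(\sigma^2\rho)$ with pole at $(0,x_0)$. This equation is uniformly parabolic, with bounded H\"older coefficients in both divergence and nondivergence form. By \cite[Section IV.13]{LSU68} and \cite{Aro68}, $\rho$ is $C^{1,2}$ for $t>0$, and for $t\in[t_0,T]$,
\[
 \rho+|\partial_x\rho|+|\partial_x^2\rho|+|\partial_t\rho|\le C\exp(-x^2/C),\qquad\rho\ge C^{-1}\exp(-Cx^2),
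\]
where $C$ depends on $t_0$. Condition (A1) follows. These estimates also bound $\int|\log\omega|\,d\rho_t$, and they bound $\int|\partial_t\rho|^s\rho^{1-s}\,dx$ when $s-1$ is small. The Gaussian exponents in the cited estimates are constant multiples of $(x-x_0)^2/t$, so $s$ can be chosen independently of $t_0$.

For the remaining term, let $Q(x)=2\rho_t(x)+\sup_{|x'-x|\le1}|\rho_t''(x')|$. Taylor's formula gives
\[
 0\le\rho_t(x)-v|\rho_t'(x)|+\tfrac12v^2Q(x),\qquad v\in[0,1].
\]
Taking $v=\sqrt{2\rho_t(x)/Q(x)}$ yields $|\rho_t'|^2/\rho_t\le2Q$, which has a Gaussian bound. Since $\sigma$ and $\partial_x\sigma$ are bounded, this proves (A2).
\end{proof}

In this setting $\int\exp(x)\,d\rho_t=\exp(x_0)$. The calibrated price $\exp(X_t)$ is then a positive local martingale with constant mean, and hence a true martingale.

\subsection{Volatility Factors}

\begin{proposition}\label{prop:factors}
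Assumption \ref{as:factor} holds in each of the following cases.
\begin{enumerate}
\item \textup{(Heston.)} $dY_t=\lambda(\bar y-Y_t)\,dt+\eta\sqrt{Y_t^+}\,dB_t$ and $f=\sqrt{y^+}$, with $\lambda,\bar y,\eta>0$, $Y_0=y_0\ge0$ and $|r|<1$.
\item \textup{(Lognormal factors.)} $dY_t=(b-PY_t)\,dt+\xi\,dB_t$ with constant $b,P,\xi$, deterministic $Y_0$, and invertible covariance $\Sigma_t$ for $t>0$. The volatility is $f=\exp(v\cdot y+v_0(t))$ with $v\in\R^d$ and $v_0$ bounded and Borel, and $|r|<1$.
\item \textup{(Uncorrelated factors.)} $r=0$, and $V$ is any nonnegative c\`adl\`ag process that satisfies \textup{(B1)}, represented as in the proof.
\end{enumerate}
The further hypotheses of Theorem \ref{thm:strong} hold in case \textup{(1)} if $2\lambda\bar y>\eta^2$, always in case \textup{(2)}, and in case \textup{(3)} if \textup{(B1)} holds with some $\delta>1$.
\end{proposition}

Case (2) contains the SABR, Scott and multifactor Bergomi volatilities. It also contains the Markovian approximations of the rough Bergomi model, in which one Brownian motion drives factors with distinct rates of mean reversion. Case (3) contains finite-state Markov chains with arbitrary positive values of $V$, and the uncorrelated rough Bergomi model.

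\begin{proof}
(1) The equation is pathwise unique, and its solution is continuous with bounded moments. Put $\alpha=2\lambda\bar y/\eta^2$ and $\zeta_t=2\lambda/(\eta^2(1-\exp(-\lambda t)))$. The noncentral chi-square law of $Y_t$ has the following description. Let $N$ be Poisson with mean $\zeta_ty_0\exp(-\lambda t)$. Given $N$, the variable $Y_t$ is Gamma with shape $\alpha+N$ and rate $\zeta_t$. Consequently $\E Y_t^{-q}$ is locally bounded for every $q\in(0,\alpha)$. This gives (B1), and also the moment condition of Theorem \ref{thm:strong} when $\alpha>1$.

On $y\ge0$ we have $f\Gamma=r\eta\,y\,\partial_y$. Integration by parts against the Gamma density gives
\[
 \E[Y_t\psi'(Y_t)]=-\E[(\alpha+N-\zeta_tY_t)\,\psi(Y_t)] .
\]
Hence \eqref{eq:ibp} holds with
\[
 c_t=r\eta\alpha,\qquad\kappa_t(Y_t)=r\eta\,\E\big[(N-\zeta_tY_t)/\sqrt{Y_t}\ \big|\ Y_t\big].
\]
On the event $N\ge1$ we have $\E[1/Y_t\mid N]=\zeta_t/(\alpha+N-1)\le\zeta_t/\alpha$. Therefore
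\[
 \norm{\kappa_t}^2_{L^2(\nu_t)}\le2\eta^2\big(\zeta_t\,\E N^2/\alpha+\zeta_t^2\,\E Y_t\big),
\]
which is locally bounded for every $\alpha>0$.

(2) The equation is linear, and $V_t$ has bounded moments of all real orders. Gaussian integration by parts gives \eqref{eq:ibp} with $c_t=0$ and
\[
 \kappa_t(y)=(\xi r)\cdot\big(v-\Sigma_t^{-1}(y-\E Y_t)\big).
\]
The norm of $\kappa_t$ in $L^2(\nu_t)$ is continuous on $(0,T]$.

(3) The space of c\`adl\`ag paths is a standard Borel space. The path of $\sqrt V$ is thus equal in law to $(f(t,Y_0),\ t\in[0,T])$ for some jointly Borel $f$, where $Y_0$ is uniform on $[0,1]$. Take $\beta=0$ and $\xi=0$, so that $Y_t=Y_0$. Then \eqref{eq:ibp} holds with $c_t=0$ and $\kappa_t=0$. In any weak solution $Y_0$ is independent of $W$, so $V$ has the prescribed law and is independent of $W$. Pathwise uniqueness for $Y$ is trivial, and c\`adl\`ag paths are bounded.
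\end{proof}

\begin{thebibliography}{FJWZ25}

\bibitem[AT10]{AT10} F. Abergel and R. Tachet. A nonlinear partial integro-differential equation from mathematical finance. \emph{Discrete Contin. Dyn. Syst.} 27 (2010), 907--917.

\bibitem[Aro68]{Aro68} D. G. Aronson. Non-negative solutions of linear parabolic equations. \emph{Ann. Scuola Norm. Sup. Pisa} 22 (1968), 607--694.

\bibitem[BBBS24]{BBBS24} C. Bayer, D. Belomestny, O. Butkovsky and J. Schoenmakers. A reproducing kernel Hilbert space approach to singular local stochastic volatility McKean--Vlasov models. \emph{Finance Stoch.} 28 (2024).

\bibitem[BHL99]{BHL99} D. Brigo, B. Hanzon and F. Le Gland. Approximate nonlinear filtering by projection on exponential manifolds of densities. \emph{Bernoulli} 5 (1999), 495--534.

\bibitem[BS13]{BS13} G. Brunick and S. Shreve. Mimicking an It\^o process by a solution of a stochastic differential equation. \emph{Ann. Appl. Probab.} 23 (2013), 1584--1628.

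\bibitem[CL20]{CL20} G. Carlier and M. Laborde. A differential approach to the multi-marginal Schr\"odinger system. \emph{SIAM J. Math. Anal.} 52 (2020), 709--717.

\bibitem[CJ18]{CJ18} N. Champagnat and P.-E. Jabin. Strong solutions to stochastic differential equations with rough coefficients. \emph{Ann. Probab.} 46 (2018), 1498--1541.

\bibitem[CLP23]{CLP23} G. Conforti, D. Lacker and S. Pal. Projected Langevin dynamics and a gradient flow for entropic optimal transport. arXiv preprint, 2023.

\bibitem[Dje22]{Dje22} M. F. Djete. Non-regular McKean--Vlasov equations and calibration problem in local stochastic volatility models. arXiv preprint, 2022.

\bibitem[Dup94]{Dup94} B. Dupire. Pricing with a smile. \emph{Risk} 7 (1994), 18--20.

\bibitem[FJWZ25]{FJWZ25} P. K. Friz, B. Jourdain, T. Wagenhofer and A. Zhou. On the weak error for local stochastic volatility models. arXiv preprint, 2025.

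\bibitem[GHL12]{GHL12} J. Guyon and P. Henry-Labord\`ere. Being particular about calibration. \emph{Risk}, January 2012.

\bibitem[GHL14]{GHL14} J. Guyon and P. Henry-Labord\`ere. \emph{Nonlinear Option Pricing}. Chapman \& Hall/CRC, 2014.

\bibitem[Gy\"o86]{Gyo86} I. Gy\"ongy. Mimicking the one-dimensional marginal distributions of processes having an It\^o differential. \emph{Probab. Theory Relat. Fields} 71 (1986), 501--516.

\bibitem[IW89]{IW89} N. Ikeda and S. Watanabe. \emph{Stochastic Differential Equations and Diffusion Processes}. Second edition, North-Holland, 1989.

\bibitem[JZ20]{JZ20} B. Jourdain and A. Zhou. Existence of a calibrated regime switching local volatility model. \emph{Math. Finance} 30 (2020), 501--546.

\bibitem[J\"un15]{Jun15} A. J\"ungel. The boundedness-by-entropy method for cross-diffusion systems. \emph{Nonlinearity} 28 (2015), 1963--2001.

\bibitem[KS91]{KS91} I. Karatzas and S. E. Shreve. \emph{Brownian Motion and Stochastic Calculus}. Second edition, Springer, 1991.

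\bibitem[LSZ20]{LSZ20} D. Lacker, M. Shkolnikov and J. Zhang. Inverting the Markovian projection, with an application to local stochastic volatility models. \emph{Ann. Probab.} 48 (2020), 2189--2211.

\bibitem[LSU68]{LSU68} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva. \emph{Linear and Quasi-linear Equations of Parabolic Type}. American Mathematical Society, 1968.

\bibitem[LeG83]{LeG83} J.-F. Le Gall. Applications du temps local aux \'equations diff\'erentielles stochastiques unidimensionnelles. In \emph{S\'eminaire de Probabilit\'es XVII}, Lecture Notes in Math. 986, Springer, 1983, 15--31.

\bibitem[Lev96]{Lev96} C. D. Levermore. Moment closure hierarchies for kinetic theories. \emph{J. Stat. Phys.} 83 (1996), 1021--1065.

\bibitem[Lip02]{Lip02} A. Lipton. The vol smile problem. \emph{Risk}, February 2002.

\bibitem[MP26]{MP26} G. Mulcahy and S. Pal. Diffusion approximations to Schr\"odinger bridges and the convergence of entropic potentials. arXiv:2609.22595, 2026.

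\bibitem[Mus24]{Mus24} S. Mustapha. Strong existence and uniqueness of a calibrated local stochastic volatility model. arXiv preprint, 2024.

\bibitem[Tre16]{Tre16} D. Trevisan. Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients. \emph{Electron. J. Probab.} 21 (2016), Paper No. 22.

\end{thebibliography}

\end{document}
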